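\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,dsfont,enumerate}
\usepackage[body={15cm,21.5cm},centering]{geometry}

\newtheorem{theor}{Theorem}[section]
\newtheorem{lem}[theor]{Lemma}
\newtheorem{prop}[theor]{Proposition}
\newtheorem{cor}[theor]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theor]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Pm}{\mathbb P}
\newcommand{\e}{\varepsilon}
\newcommand{\Aa}{\boldsymbol a}
\newcommand{\Bb}{\boldsymbol b}
\newcommand{\Ss}{\bar{\boldsymbol s}}
\newcommand{\Ac}{\bar{\mathcal A}}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Qc}{\mathcal Q}
\newcommand{\Rc}{\mathcal R}
\newcommand{\Ld}{\operatorname{L}}
\newcommand{\Id}{\operatorname{Id}}
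\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\one}{\mathds 1}
\newcommand{\cro}[1]{[\![#1]\!]}
\newcommand{\step}[1]{\medskip\noindent\textit{Step} #1.}

\title{On the Bourgain--Spencer conjecture at arbitrary ellipticity contrast}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The ensemble average of the solution of a divergence-form elliptic equation with random coefficients solves a closed equation, whose coefficient is a convolution operator. Bourgain discovered that, for weak disorder, the kernel of this operator decays unexpectedly fast. The Bourgain--Spencer conjecture predicts that ensemble averages can be homogenized to any order below $2d$, whatever the strength of the disorder. We prove this conjecture. First, for any ellipticity contrast, we show that the kernel is $O(|x|^{-3d})$ as soon as the coefficients are mixing at an algebraic rate with exponent $\gamma>2d$. Second, we identify its leading term through the covariance of the homogenization commutator; this produces a term $\e^{2d}|\log\e|$ in the expansion of ensemble averages. Third, for $\gamma\le2d$ we obtain every decay exponent below $d+\gamma$. We also show that these exponents cannot be raised.
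\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $d\ge2$, and let $\Aa$ be a stationary, jointly measurable random field of $d\times d$ matrices on $\R^d$, not necessarily symmetric, such that almost surely
\begin{equation}\label{eq:ell}
e\cdot\Aa(x)e\ge\tfrac1{C_0}|e|^2,\qquad|\Aa(x)e|\le C_0|e|,\qquad x,e\in\R^d.
\end{equation}
For a deterministic $f\in\Ld^2(\R^d)^d$ and $\e>0$, let $u_{\e,f}$ be the Lax--Milgram solution of
\[-\nabla\cdot\Aa(\tfrac\cdot\e)\nabla u_{\e,f}=\nabla\cdot f\qquad\text{in }\R^d.\]
Random fluctuations limit the accuracy of two-scale expansions of $\nabla u_{\e,f}$ to order $\e^{d/2}$, see~\cite{Gu,DO}. The expectation is not subject to this limitation. It solves
\begin{equation}\label{eq:av}
-\nabla\cdot\Ac(\e\nabla)\,\E[\nabla u_{\e,f}]=\nabla\cdot f
\end{equation}
for a deterministic convolution operator $\Ac(\nabla)$, and it can be expanded in powers of $\e$ as far as the regularity of the symbol of $\Ac(\nabla)$ allows. The \emph{Bourgain--Spencer conjecture}, as formulated in~\cite[Conjecture~1.3]{DGL} and~\cite[Conjecture~1]{D}, states that under suitable mixing assumptions this symbol is of class $C^{2d-}$ at the origin, with no restriction on $C_0$.

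For small ellipticity contrast $\delta$, Duerinckx, Lemm and Pagano~\cite{DLP} proved that the kernel of $\Ac(\nabla)$ decays with exponent $3d-O(\delta)$ under stretched exponential mixing. They extended to the continuum the lattice results of Bourgain~\cite{B} and of Kim and Lemm~\cite{KL}. Bhagwati and Lemm~\cite{BL} recently reached the exponent $3d$ for i.i.d.\ coefficients on $\Z^d$, again for small $\delta$. This paper goes beyond these results in three directions.
\begin{enumerate}[---]
\item First, we remove the smallness assumption and the loss in the exponent. The kernel is $O(|x|^{-3d})$ for every $C_0$, which proves the conjecture; see Theorem~\ref{th:decay}. The proof also covers symmetric coefficients on $\Z^d$.
\smallskip\item Second, we compute the kernel to leading order; see Theorem~\ref{th:asymp}. It follows that the expansion of $\E[\nabla u_{\e,f}]$ contains an explicit term of order $\e^{2d}|\log\e|$.
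\smallskip\item Third, we treat all algebraic $\alpha$-mixing rates, a case left open in~\cite[Section~5.2]{DLP} even at small contrast. For a rate $r^{-\gamma}$, the critical decay exponent is $d+\gamma\wedge2d$.
\end{enumerate}
For $\gamma\le2d$ our bound loses an arbitrarily small power, and we do not decide the endpoint.

\subsection*{Plan of the paper}
Section~\ref{sec:back} recalls the background and explains the method. The results are stated in Section~\ref{sec:main}. Section~\ref{sec:det} introduces a cut-off version of the scattering operator, and Section~\ref{sec:fluct} estimates its fluctuations. The main theorems are proved in Section~\ref{sec:kernel}. Section~\ref{sec:appl} treats ensemble averages, optimality, and the lattice.

\section{Background on ensemble averages}\label{sec:back}

\subsection{Correctors and the averaged operator}
Write $P=\E$ and $P^\bot=\Id-\E$. Assuming ergodicity, let $\nabla\varphi$ be the matrix of corrector gradients: its columns are the centered, square-integrable stationary gradient fields with $\nabla\cdot\Aa(\Id+\nabla\varphi)=0$. The homogenized matrix and the homogenization commutator~\cite{DGO} are
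\[\bar\Aa:=\E[\Aa(\Id+\nabla\varphi)],\qquad\Xi:=(\Aa-\bar\Aa)(\Id+\nabla\varphi).\]
Note that $\E[\Xi]=0$. Let $\bar G$ be the Green's function of $-\nabla\cdot\bar\Aa\nabla$, and set $H:=\nabla^2\bar G$ on $\R^d\setminus\{0\}$. This function is smooth, even, and homogeneous of degree $-d$.

For a deterministic $\phi\in\Ld^2(\R^d)^d$, let $\nabla w\in\Ld^2(\R^d\times\Omega)^d$ be the unique gradient field with
\begin{equation}\label{eq:defA}
\E[\nabla w]=0,\qquad\nabla\cdot P^\bot\Aa(\phi+\nabla w)=0,
\end{equation}
and set $\Ac(\nabla)\phi:=\E[\Aa(\phi+\nabla w)]$. This defines a bounded convolution operator, with symbol denoted by $\Ac(i\xi)$, for which~\eqref{eq:av} holds; see~\cite[Lemma~2.1]{DLP}. The construction goes back to Conlon and Naddaf~\cite{CN} and to Sigal~\cite{S}. Following~\cite{DLP}, we measure the kernel of an operator $A$ by
\[\cro{A}(x,y):=\|\one_{Q(x)}A\one_{Q(y)}\|_{\Ld^2(\R^d)^d\to\Ld^2(\R^d)^d},\]
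where $Q(x)$ is the unit cube centered at $x$. We write $\langle x\rangle:=(1+|x|^2)^{1/2}$.

\subsection{Earlier results}
The works~\cite{B,KL,DLP,BL} estimate every term of the Neumann series for $\Ac(\nabla)$ and need a small contrast $\delta$ to sum it. Under stretched exponential mixing, \cite[Theorem~3.1]{DLP} gives, for $\delta\le1/C$,
\[\cro{\Ac(\nabla)-\E[\Aa]}(x,y)\le C\delta^2\log(2+|x-y|)^C\langle x-y\rangle^{C\delta-3d},\]
together with $\Ld^q$ versions. For scalar i.i.d.\ coefficients on $\Z^d$, $d\ge3$, and small $\delta$, the off-diagonal bound $C\delta^4\langle x-y\rangle^{-3d}$ is proved in~\cite{BL} and shown to be sharp. In that paper the name of the conjecture refers to the removal of the loss $C\delta$ at small contrast.

Much less was known at arbitrary contrast. Duerinckx~\cite{D} expanded ensemble averages to any order below $d$ for Gaussian coefficients. Conlon and Dabkowski~\cite{CD} obtained the kernel decay $|x|^{-d-\beta}$ on the lattice, for some $\beta>0$.

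\subsection{The method}
To study the kernel at distance $R$, we choose a scale $L$ slightly below $R$ and resum exactly all frequencies above $1/L$. This replaces $\Aa-\bar\Aa$ by a random operator $T_L$ that is local on scale $L$. On low frequencies, its fluctuations have size about $L^{-d/2}$, whatever the contrast. A \emph{finite} expansion in these fluctuations then suffices. On low frequencies, the terms of order two and three are local and do not reach distance $R$, so the first contribution has order four and relative size $L^{-2d}$.

Several ingredients are borrowed. Scattering operators relative to a reference medium are classical for composites~\cite{ZD}. Integrating a propagator scale by scale is the idea of Wilson and Polchinski~\cite{P}; see~\cite{Duch} for a probabilistic version. Central limit scaling was obtained by other renormalization schemes in~\cite{AKM,GO}. The cancellation of reducible terms is due to Bourgain~\cite{B}, and the role of the path $(x,y,x,y)$ is known from~\cite{KL,DLP}. Estimating the symbol in integral norms is an idea of~\cite{CN}.

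\section{Main results}\label{sec:main}

\subsection{Statistical assumptions}
Besides~\eqref{eq:ell}, we assume one of the following conditions for some $\gamma>0$. Each implies ergodicity.
\begin{enumerate}
\item[\textbf{(M$_\gamma$)}] \emph{Algebraic $\alpha$-mixing.} If $r\ge1$ and $U,V$ are unions of at most five balls of radius $r$, with $\dist(U,V)\ge r$, then for all $A\in\sigma(\Aa|_U)$ and $B\in\sigma(\Aa|_V)$,
\[|\Pm[A\cap B]-\Pm[A]\Pm[B]|\le C_0r^{-\gamma}.\]
In this case we set $\delta:=\|\Aa-\E[\Aa]\|_{\Ld^\infty}$.
\smallskip\item[\textbf{(G$_\gamma$)}] \emph{Gaussian coefficients.} We have $\Aa=A_0(G)$, where $A_0$ is $C^1$, satisfies~\eqref{eq:ell}, and $|\nabla A_0|\le C_0$. Here $G$ is a centered stationary Gaussian field with at most $C_0$ components and continuous covariance $c$. For each $r\ge1$, the function $c$ agrees on $\{|x|\ge r\}$ with the Fourier transform of a function of $\Ld^1$ norm at most $C_0r^{-\gamma}$. In this case we set $\delta:=\|A_0-\E[\Aa]\|_{C^1_b}$.
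\end{enumerate}
The mixing assumption of~\cite{DLP} implies (M$_\gamma$) for every $\gamma$. The requirement on $c$ in (G$_\gamma$) holds if $|\nabla^jc(x)|\lesssim\langle x\rangle^{-\gamma-j}$ for $j\le d$, by dyadic decomposition. It also holds if $c=c_0*c_0$ with $\|c_0\one_{|x|\ge r}\|_{\Ld^2}\lesssim\langle r\rangle^{-\gamma}$ for $r\ge0$: subtract from $c$ the self-convolution of $c_0\one_{|x|<r/2}$.

The number $\delta$ is \emph{not} assumed small. Unless indicated by a subscript, constants depend only on $d,C_0,\gamma$.

\subsection{Decay and asymptotics of the kernel}

\begin{theor}[Main result 1]\label{th:decay}
Assume \eqref{eq:ell} and either \emph{(M$_\gamma$)} or \emph{(G$_\gamma$)}. For all $x,y\in\R^d$,
\begin{align}
\cro{\Ac(\nabla)-\E[\Aa]}(x,y)&\lesssim\delta^2\langle x-y\rangle^{-3d}&&\text{if }\gamma>2d,\label{eq:main1}\\
\cro{\Ac(\nabla)-\E[\Aa]}(x,y)&\lesssim_\eta\delta^2\langle x-y\rangle^{\eta-d-\gamma}&&\text{if }\gamma\le2d,\text{ for all }\eta>0.\label{eq:main2}
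\end{align}
The symbol belongs to $C^s_b$ for every $s<\gamma\wedge2d$. In particular, the Bourgain--Spencer conjecture holds whenever $\gamma\ge2d$.
\end{theor}

Fix a real Schwartz function $\zeta$ with $\|\zeta\|_{\Ld^2}=1$ whose Fourier transform is supported in the unit ball, and let $\zeta_R:=R^{-d/2}\zeta(\cdot/R)$.

\begin{theor}[Main result 2]\label{th:asymp}
Under the same assumptions with $\gamma>2d$, there are $\beta=\beta(d,C_0,\gamma)>0$ and a $4$-tensor $\Qc$, independent of $\zeta$, such that $|\Qc|\lesssim\delta^2$ and
\begin{equation}\label{eq:Q}
\Big|\Cov\Big[\int\zeta_R\,\Xi\,;\int\zeta_R\,\Xi\Big]-\Qc\Big|\lesssim_\zeta\delta^2R^{-\beta},\qquad R\ge1.
\end{equation}
Let $\Gamma,\Gamma'$ be independent centered Gaussian matrices with covariance $\Qc$, and set
\begin{equation}\label{eq:Kinf}
\Kc(x):=\E\big[\Gamma H(x)\Gamma'H(x)\Gamma H(x)\Gamma'\big],
\end{equation}
which is homogeneous of degree $-3d$. Then
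\[\cro{\Ac(\nabla)-\E[\Aa]-(\one_{|\cdot|>1}\Kc)*}(x,y)\lesssim\delta^2\langle x-y\rangle^{-3d-\beta}.\]
\end{theor}

\begin{rem}[$\Ld^q$ bounds]
The proofs write $\one_{Q(x)}\Ac(\nabla)\one_{Q(y)}$ as a sum of two operators. One has a bounded kernel of the stated size. The other has $\Ld^2$ norm $O(|x-y|^{-N})$ for every $N$. Hence, if $\Ac(\nabla)$ is bounded on $\Ld^{q_0}$, interpolation gives the same decay exponents on $\Ld^q$ for all $q$ strictly between $2$ and $q_0$. At small contrast, the Neumann series gives this boundedness for $1+C\delta<q_0<1/(C\delta)$, as in~\cite{DLP}.
\end{rem}

\begin{prop}[Discrete setting]\label{prop:lattice}
Theorems~\ref{th:decay} and~\ref{th:asymp} also hold for the operator $\nabla^*\cdot\Aa\nabla$ on $\Z^d$, if $\Aa$ is symmetric and satisfies~\eqref{eq:ell} and \emph{(M$_\gamma$)}. This includes i.i.d.\ coefficients of any contrast in any dimension $d\ge2$.
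\end{prop}

\subsection{Application: homogenization of ensemble averages}
For $k<\gamma\wedge2d$, let $\Ac_k(i\xi)$ be the term of degree $k$ in the Taylor expansion of the symbol at the origin. Define $\nabla\tilde u^n$ by
\[-\nabla\cdot\bar\Aa\nabla\tilde u^0=\nabla\cdot f,\qquad-\nabla\cdot\bar\Aa\nabla\tilde u^n=\nabla\cdot\sum_{k=1}^n\Ac_k(\nabla)\nabla\tilde u^{n-k}.\]

\begin{cor}\label{cor:hom}
Let $f$ be a Schwartz field and $0<\e\le\frac12$. For all $0<s<\gamma\wedge2d$,
\[\Big\|\E[\nabla u_{\e,f}]-\sum_{0\le n<s}\e^n\nabla\tilde u^n\Big\|_{\Ld^2(\R^d)}\lesssim_{f,s}\e^s.\]
If $\gamma>2d$, then
\[\Big\|\E[\nabla u_{\e,f}]-\sum_{0\le n<2d}\e^n\nabla\tilde u^n-\e^{2d}|\log\e|\,\nabla\tilde w\Big\|_{\Ld^2(\R^d)}\lesssim_f\e^{2d},\]
where
\[-\nabla\cdot\bar\Aa\nabla\tilde w=\nabla\cdot\Pc(\nabla)\nabla\tilde u^0,\qquad\Pc(\nabla):=\frac1{(2d)!}\int_{\mathbb S^{d-1}}\Kc(z)\,(z\cdot\nabla)^{2d}\,dz.\]
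\end{cor}

\subsection{Optimality}
Item~(i) below is a continuum counterpart of the sharpness result of~\cite{BL}. Item~(ii) applies at any contrast.

\begin{prop}\label{prop:opt}\
\begin{enumerate}[(i)]
\item Let $\Aa=(1+tg)\Id$, where $|g|\le1$ is stationary and centered, has a finite range of dependence, and $\int\E[g(0)g(x)]\,dx>0$. For small $t\ne0$ we have $\Kc\not\equiv0$, and $\nabla\tilde w\ne0$ unless $\nabla\cdot f=0$.
\item Let $d\ge3$ and $\gamma>2d$. If $\Aa$ is symmetric and has the same law as $O^T\Aa(O\cdot)O$ for all $O\in O(d)$, then $\Kc\equiv0$ only if $\Qc=0$.
\item For each $\gamma\le2d$, there is a family of fields satisfying~\eqref{eq:ell} and \emph{(M$_\gamma$)} with a common $C_0$, on which~\eqref{eq:main2} does not hold uniformly for any $\eta<0$.
\end{enumerate}
\end{prop}

\section{Deterministic estimates}\label{sec:det}

From now on, an estimate containing an unspecified $\eta$ or $N$ is claimed for all $\eta>0$ and $N<\infty$, with a constant depending on them. When a scale $L$ is under consideration, $X\prec Y$ means $X\lesssim L^\eta Y$. The \emph{spectrum} of a function is the support of its Fourier transform, and $B_r$ is the ball of radius $r$ at the origin. Scalar estimates are applied to matrices entry by entry. We may assume $\delta>0$.

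\subsection{Representation formula}
Let $\Bb:=\Aa-\bar\Aa$, and let $\Ss$ be the symmetric part of $\bar\Aa$. The energy estimate gives $\|\nabla\varphi\|_{\Ld^2(\Omega)}\lesssim\delta$, and $\bar\Aa-\E[\Aa]=\E[(\Aa-\E[\Aa])\nabla\varphi]$. Hence
\begin{equation}\label{eq:b}
|\Bb|\lesssim\delta\lesssim1,\qquad|\E[\Bb]|\lesssim\delta^2.
\end{equation}
Fourier multipliers act on $\Ld^2(\R^d)^d$ and $\Ld^2(\R^d\times\Omega)^d$. By the spectral theorem, they also act on the space $\Ld^2(\Omega)^d$ of stationary fields. Let $K$ be the multiplier with symbol $\xi\otimes\xi/(\xi\cdot\bar\Aa\xi)$, set to $0$ at $\xi=0$. Its kernel equals $-H$ away from the origin, and
\[K=K^*,\qquad0\le K\le\Ss^{-1},\qquad K\Ss K=K.\]
On any of the three spaces, call a self-adjoint operator $M$ \emph{admissible} if $0\le M\le\Ss^{-1}$.

\begin{lem}\label{lem:T}
If $M$ is admissible, then $\|(1+M\Bb)^{-1}\|\lesssim1$. The operator
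\[T[M]:=\Bb(1+M\Bb)^{-1}\]
satisfies $\|T[M]\|\lesssim\delta$ and $\|T[M]-\Bb\|\lesssim\delta^2$. If $M+\Delta$ is also admissible, then $T:=T[M]$ and $T':=T[M+\Delta]$ satisfy
\begin{equation}\label{eq:res}
T'=T-T\Delta T'=T-T'\Delta T.
\end{equation}
Suppose further that $T=\bar T+\tilde T$ and that $W:=(1+\bar T\Delta)^{-1}$ exists. Set $W':=(1+\Delta\bar T)^{-1}$, $\Dc:=\Delta W$, and $\Rc:=\Delta-\Delta T'\Delta$. Then
\begin{gather}
T'=W\bar T+W(\tilde T-\tilde T\Rc\tilde T)W',\label{eq:cent}\\
\Rc=\Dc-\Dc\tilde T\Rc=\Dc-\Rc\tilde T\Dc.\label{eq:R}
\end{gather}
\end{lem}

\begin{proof}
Let $J=M^{1/2}$, so that $J\Ss J\le1$. Choose $\sigma\in(0,1]$, depending only on $C_0$, with $e\cdot\Aa e\ge\sigma\,e\cdot\Ss e$. Then
\[\operatorname{Re}\,(1+J\Bb J)\ge1-(1-\sigma)J\Ss J\ge\sigma.\]
So $(1+M\Bb)^{-1}=1-J(1+J\Bb J)^{-1}J\Bb$ is bounded, and the norm estimates follow from~\eqref{eq:b}.

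Identity~\eqref{eq:res} is the resolvent identity. It gives $(1+T\Delta)^{-1}=1-T'\Delta$, hence $\Rc=\Delta(1+T\Delta)^{-1}$. Comparing this inverse with $W$ yields~\eqref{eq:R} and $(1+T\Delta)^{-1}=W-W\tilde T\Rc$. Finally,
\[T'-W\bar T=(1+T\Delta)^{-1}T-\bar TW'=(1+T\Delta)^{-1}\tilde TW',\]
which proves~\eqref{eq:cent}.
\end{proof}

Equation~\eqref{eq:defA} reads $\nabla w=-KP^\bot\Bb(\phi+\nabla w)$, and the corrector equation has the same form. Therefore
\begin{equation}\label{eq:rep}
\Ac(\nabla)=\bar\Aa+PT[KP^\bot]P,\qquad\Xi=T[K]\Id,\qquad\nabla\varphi=-K\Xi.
\end{equation}
In particular $\|\Ac(\nabla)-\E[\Aa]\|\lesssim\delta^2$, which settles our estimates for bounded $|x-y|$.

We shall use Meyers' estimate: for some $p_0\in(2,4]$ depending only on $d,C_0$,
\begin{equation}\label{eq:meyers}
\|K\|_{\Ld^{p_0}(\Omega)\to\Ld^{p_0}(\Omega)}+\|T[K]\|_{\Ld^{p_0}(\Omega)\to\Ld^{p_0}(\Omega)}\lesssim1.
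\end{equation}
Indeed, by transference~\cite{CW}, both $K$ and the orthogonal projection $K_{\Id}$ onto centered stationary gradients are bounded on $\Ld^p(\Omega)$ for $1<p<\infty$. By interpolation, the norm of $K_{\Id}$ tends to $1$ as $p\to2$. The gradient $F=(1+K\Bb)^{-1}h-h$ solves $F=K_{\Id}((1-t\Aa)F-t\Bb h)$ for any $t>0$. For a suitable $t$ we have $\|1-t\Aa\|_{\Ld^\infty}<1$, so this equation is a contraction for $p$ close to $2$.

\subsection{Cut-off operators}
Fix a smooth radial $\chi$ with $\one_{B_1}\le\chi\le\one_{B_2}$, and let $S_L$ be the multiplier $\chi(L\xi)$. For $L\ge1$, set
\[T_L:=T[K(1-S_L)],\qquad\bar T_L:=\E[T_L],\qquad\tilde T_L:=T_L-\bar T_L.\]
By stationarity, $\bar T_L$ is a multiplier.

Let $\ell\le L\le\infty$ and $\Delta=K(S_\ell-S_L)$, with $S_\infty:=0$. The operator $M':=K(1-S_\ell)+\Delta P$ is admissible. Averaging~\eqref{eq:res} shows that $1-PT[M']P\Delta$ is the inverse of $1+\bar T_\ell\Delta$. Thus
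\begin{equation}\label{eq:W}
\|(1+\bar T_\ell\Delta)^{-1}\|+\|(1+\Delta\bar T_\ell)^{-1}\|\lesssim1.
\end{equation}

\subsection{Locality}
Call an operator $A$ on $\Ld^2(\R^d)^d$ \emph{$L$-local} if $A_k:=e^{-ik\cdot x}Ae^{ik\cdot x}$ satisfies $\|\nabla_k^jA_k\|\lesssim_jL^j$ for all $j\ge0$. For a multiplier, this means that the $j$th derivatives of the symbol are $O(L^j)$. The property is stable under products and adjoints, and under inversion when the inverse is bounded. It holds for $K(1-S_L)$ and for bounded multiplication operators. Hence
\begin{equation}\label{eq:loc}
(1+K(1-S_L)\Bb)^{-1},\quad\delta^{-1}T_L,\quad\delta^{-2}(T_L-\Bb),\quad\delta^{-2}\bar T_L\quad\text{are $L$-local.}
\end{equation}

\begin{lem}\label{lem:loc}
Let $A$ be $\ell$-local.
\begin{enumerate}[(i)]
\item For all $U,V\subset\R^d$, we have $\|\one_UA\one_V\|\lesssim\langle\dist(U,V)/\ell\rangle^{-N}$. In particular, $A$ acts on constants and on realizations of stationary fields.
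\item If $L\ge\ell$ and $g$ has spectrum in $B_{100/L}$, then $\|Ag-(A\Id)g\|\lesssim\frac\ell L\|g\|$ in $\Ld^2(\R^d)$. The same holds in $\Ld^2(\Omega)$ if $A$ and $g$ are stationary.
\end{enumerate}
\end{lem}

\begin{proof}
Let $r=\dist(U,V)\ge\ell$. The operator $(2\pi)^{-d}\int\hat\chi(k)A_{3k/r}\,dk$ has range less than $r$. All moments of $\hat\chi$ of positive order vanish, so by Taylor's formula this operator differs from $A$ by $O((\ell/r)^N)$. This proves~(i).

On a cube of side $\ell$ centered at $z$, write
\[Ag-(A\Id)g=A(g-g(z))-(A\Id)(g-g(z)).\]
By~(i), the squared $\Ld^2$ norm on that cube is bounded by a constant times
\[\ell^{d+2}\sup_y\langle\tfrac{y-z}\ell\rangle^{-N}|\nabla g(y)|^2\lesssim\ell^2\int\langle\tfrac{y-z}\ell\rangle^{-N}|\nabla g(y)|^2\,dy.\]
Here we used that $\nabla g$ is reproduced by a Schwartz kernel on scale $\ell$. Sum over cubes, or take the expectation, and use $\|\nabla g\|\lesssim\|g\|/L$.
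\end{proof}

The pathwise action of $T_L$ on stationary fields agrees with its action on $\Ld^2(\Omega)^d$, since both solve the same equation. Set $\Xi_L:=T_L\Id$. By~\eqref{eq:res} and~\eqref{eq:rep},
\begin{equation}\label{eq:Xi}
\Xi=T_L(\Id+S_L\nabla\varphi)=\Xi_L-T[K]KS_LP^\bot\Xi_L.
\end{equation}

\subsection{The smoothed kernel}
Let $\Pi_L:=S_{L/50}$, and let $\rho$ be the kernel of $\Pi_1$. Thus $\hat\rho=1$ on $B_{50}$ and $\hat\rho=0$ outside $B_{100}$. With $\rho^L_x:=L^{-d/2}\rho(\frac\cdot L-x)$, define
\[\tau_L(x,y):=\delta^{-1}\langle\rho^L_x,\tilde T_L\rho^L_y\rangle\in\R^{d\times d},\qquad m_p(L):=\sup_{x,y}\E[|\tau_L(x,y)|^p].\]
By Lemma~\ref{lem:loc},
\begin{equation}\label{eq:tau}
|\tau_L(x,y)|\lesssim\langle x-y\rangle^{-N},\qquad(\Pi_LP^\bot\Xi_L)(Lx)=\delta\int\tau_L(x,y)\,dy.
\end{equation}
To \emph{work on scale $L$} means to replace $\Aa$ by $\Aa(L\cdot)$ and to drop the index $L$. Then $\delta\tau$ is the integral kernel of $\Pi\tilde T\Pi$.

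With $\bar\Aa$ kept fixed, $T_L$ makes sense for every field in the convex class $\mathfrak A$ of fields $\Aa'$ with $e\cdot\Aa'e\ge|e|^2/C_0$ and $|\Aa'-\bar\Aa|\le C\delta$. We say that a Hilbert-valued variable $X=X(\Aa)$ is \emph{localized at $x$ on scale $L$} if it is continuous under almost everywhere convergence in $\mathfrak A$, and if for $\Aa',\Aa''\in\mathfrak A$ and $r\ge1$,
\begin{gather*}
|X(\Aa')|\lesssim1,\qquad|X(\Aa')-X(\Aa'')|\lesssim\delta^{-1}\|\Aa'-\Aa''\|_{\Ld^\infty},\\
|X(\Aa')-X(\Aa'')|\lesssim r^{-N}\quad\text{if $\Aa'=\Aa''$ on $Lx+B_{Lr}$.}
\end{gather*}
The operators $T_L$ associated with $\Aa'$ and $\Aa''$ differ by
\[(1+\Bb'M)^{-1}(\Aa'-\Aa'')(1+M\Bb'')^{-1},\qquad M=K(1-S_L),\]
and the outer factors are $L$-local. Hence the $\Ld^2(\R^d)$-valued variables $\delta^{-1}\tilde T_L\rho^L_x$ and $\delta^{-1}\tilde T_L^*\rho^L_x$ are localized at $x$. So is $\langle x-y\rangle^N\tau_L(x,y)$, uniformly in $y$; for the last property, take the geometric mean of the bounds $r^{-N'}$ and $\langle x-y\rangle^{-N'}$.

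\section{Fluctuations of the cut-off operator}\label{sec:fluct}

\subsection{Decoupling}
The following lemma is the only place where (M$_\gamma$) or (G$_\gamma$) is used quantitatively.

\begin{lem}\label{lem:dec}
Let $2\le n\le6$, and let $X_i$ be localized at $x_i$ on scale $L$, for $1\le i\le n$.
\begin{enumerate}[(i)]
\item Let $\{1,\dots,n\}=I\sqcup J$, with $|x_i-x_j|\ge r\ge1$ for $i\in I$ and $j\in J$. Assume that the $X_i$ are scalar, except possibly for one index in $I$ and one in $J$, for which they lie in a common Hilbert space. Then the products $X_I,X_J$ satisfy
\[|\E\langle P^\bot X_I,X_J\rangle|\lesssim r^{-N}+(Lr)^{-\gamma}.\]
\item If $X_1,X_n$ take values in $\Ld^2(\R^d)$ and the other variables are scalar, then their joint cumulant satisfies
\[\int\big|\kappa\big(X_1(\xi),X_2,\dots,X_{n-1},X_n(\xi)\big)\big|\,d\xi\lesssim r^{-N}+(Lr)^{-\gamma},\qquad r:=\langle x_1-x_n\rangle.\]
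\end{enumerate}
\end{lem}

\begin{proof}
(i) We may assume $r\ge3$. In $X_i$, replace $\Aa$ by $\bar\Aa$ outside $Lx_i+B_{Lr/3}$, at a cost $O(r^{-N})$. Then $X_I$ and $X_J$ depend on unions $U,V$ of at most five balls of radius $Lr/3$, with $\dist(U,V)\ge Lr/3$.

Under (M$_\gamma$), we use the Hilbert-valued mixing inequality of~\cite{DP}, which can be seen as follows. Approximate $X_I,X_J$ by simple functions on partitions $(A_i)$ and $(B_j)$. The matrix $(\Pm[A_i\cap B_j]-\Pm[A_i]\Pm[B_j])$ has $\ell^\infty\to\ell^1$ norm at most $4C_0(Lr/3)^{-\gamma}$. By Grothendieck's inequality, its pairing with the scalar products of vectors in the unit ball of a Hilbert space is at most a universal constant times this norm.

Under (G$_\gamma$), approximate $G$ on $U\cup V$ by step functions with values $G(z)$ at finitely many points $z\in U\cup V$. Gaussian interpolation expresses the covariance as
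\[\int_0^1\sum_{z\in U,\,z'\in V}c(z-z')\,\E\big\langle\partial_zX_I(G),\partial_{z'}X_J(sG+\sqrt{1-s^2}\,G')\big\rangle\,ds,\]
where $G'$ is an independent copy of $G$. Insert $c(z-z')=\int e^{i\xi\cdot(z-z')}h(\xi)\,d\xi$ with $\|h\|_{\Ld^1}\lesssim(Lr)^{-\gamma}$. The Lipschitz bound and $|\nabla A_0|\le\delta$ give $|\sum_ze^{i\xi\cdot z}\partial_zX_I|\lesssim1$, and likewise for $X_J$. The claim follows.

\smallskip
(ii) Order the points by their distance to $x_1$. This gives a splitting with $1\in I$, $n\in J$, and a gap of at least $|x_1-x_n|/5$. The cumulant is a sum of products of moments $\E[X_B]$. It becomes zero when each moment is replaced by $\E[X_{B\cap I}]\E[X_{B\cap J}]$, since this corresponds to independent groups.

Make these replacements one at a time. If $B$ contains both $1$ and $n$, the error is bounded in $\Ld^1(d\xi)$ by~(i), after multiplying $X_1$ by a deterministic function of modulus one. If $B$ contains exactly one of them, the error is bounded in $\Ld^2(d\xi)$ by~(i) and duality. If it contains neither, the error is a scalar bounded by~(i). The Cauchy--Schwarz inequality in $\xi$ handles the other factors.
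\end{proof}

\begin{lem}[Rosenthal-type inequality]\label{lem:ros}
Let $X(z)$, $z\in\R^d$, be centered scalar variables, localized at $z$ on scale $\ell$, and let $\mu_k:=\sup_z\E[|X(z)|^k]$. Let $\lambda\ge1$, $\|w\|_{\Ld^1}\lesssim1$, and $\|w\|_{\Ld^\infty}\lesssim\lambda^{-d}$. For $p\in\{2,4,6\}$,
\[\E\Big[\Big|\int wX\Big|^p\Big]\lesssim\lambda^\eta\big((\lambda^{-d}\mu_2)^{p/2}+\lambda^{-d(p-1)}\mu_p\big)+\lambda^{-N}+\ell^{-\gamma}.\]
\end{lem}

\begin{proof}
Expand the power. Group $z_1,\dots,z_p$ into clusters by joining points at distance at most $\lambda^\eta$. By Lemma~\ref{lem:dec}(i), the expectation factorizes over clusters up to $O(\lambda^{-N}+\ell^{-\gamma})$, and a singleton gives a zero factor.

After integration against the weights, a cluster of size $k\ge2$ contributes $O(\lambda^{C\eta}\nu_k)$, where $\nu_k:=\lambda^{-d(k-1)}\mu_k$. By H\"older's inequality $\nu_k$ is log-convex in $k$, so $\nu_k\le(\nu_2^{1/2}\vee\nu_p^{1/p})^k$ for $2\le k\le p$. Multiply over clusters and rename $\eta$.
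\end{proof}

\subsection{Qualitative smallness}
Set $\omega(\ell):=\|S_{\ell/2}\Xi_\ell\|_{\Ld^2(\Omega)}$. The two identities in~\eqref{eq:Xi}, together with $\E[\Xi]=0$, give
\begin{equation}\label{eq:omega}
\omega(\ell)\lesssim\|S_{\ell/2}\Xi\|_{\Ld^2(\Omega)},\qquad\omega(\ell)\lesssim\|\Pi_\ell P^\bot\Xi_\ell\|_{\Ld^2(\Omega)}.
\end{equation}
Let $L\ge50\ell$, and let $f,g$ be deterministic with spectrum in $B_{100/L}$. By~\eqref{eq:res} we have $|\langle f,T_Lg\rangle|\lesssim\|f\|\|S_{\ell/2}T_\ell g\|$. Lemma~\ref{lem:loc}(ii) with $A=S_{\ell/2}T_\ell$ then yields
\begin{equation}\label{eq:weak}
\|\langle f,T_Lg\rangle\|_{\Ld^2(\Omega)}\lesssim\big(\omega(\ell)+\tfrac\ell L\big)\|f\|_{\Ld^2}\|g\|_{\Ld^2}.
\end{equation}
By ergodicity, $\|S_L\Xi\|_{\Ld^2(\Omega)}\to0$ as $L\to\infty$. The next lemma serves only to make our constants independent of the law of $\Aa$.

\begin{lem}\label{lem:qual}
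The convergence $\|S_L\Xi\|_{\Ld^2(\Omega)}\to0$ holds at a rate depending only on $d,C_0,\gamma$. Consequently, the same is true of $\delta^2m_2(L)\to0$.
\end{lem}

\begin{proof}
Norms are taken in $\Ld^2(\Omega)$, and $\sigma>0$ denotes exponents depending only on $d,C_0,\gamma$.

\step1 Ellipticity of $\Ss+\E[\Xi_\ell]$.

For $e\in\R^d$, let $M=K(1-S_\ell)$, $h=\Xi_\ell e$, and $F=e-Mh$. Then $h=\Bb F$ and $\E[F]=e$. Since $M\Ss M\le M$,
\[\tfrac1{C_0}|e|^2\le\E[F\cdot\Aa F]=e\cdot(\Ss+\E[\Xi_\ell])e+\E[h\cdot(M\Ss M-M)h]\le e\cdot(\Ss+\E[\Xi_\ell])e.\]

\step2 Choice of a scale.

Fix a unit vector $e$ and an integer $\lambda\ge100$. The annuli $\{\frac1{\lambda\ell}\le|\xi|\le\frac2\ell\}$, for $\ell=\lambda^{2j}$ and $1\le j\le\lambda^2$, are disjoint. One of them therefore carries a spectral mass $O(\lambda^{-2})$ of $\nabla\varphi\,e$. For that $\ell$, set $v:=S_{\lambda\ell}\nabla\varphi\,e$. By~\eqref{eq:Xi} and Lemma~\ref{lem:loc}(ii),
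\begin{equation}\label{eq:pig}
\Xi e=T_\ell(e+v)+O(\lambda^{-1})=\Xi_\ell(e+v)+O(\lambda^{-1}).
\end{equation}
The field $Y:=S_{\lambda\ell/4}P^\bot\Xi_\ell$ is bounded, and $\|Y\|\lesssim\lambda^{-\sigma}$ by~\eqref{eq:tau} and Lemma~\ref{lem:ros}.

\step3 Conclusion.

We test~\eqref{eq:pig} with $v$. Since $v=K\Ss v$ and $\chi\ge\chi^2$,
\[\E[v\cdot\Xi e]=-\E[v\cdot\Ss\nabla\varphi\,e]\le-\E[v\cdot\Ss v].\]
The product $v\otimes(e+v)$ has spectrum in $B_{4/(\lambda\ell)}$. So $\Xi_\ell$ can be replaced by $\E[\Xi_\ell]+Y$ in $\E[v\cdot\Xi_\ell(e+v)]$. By~\eqref{eq:meyers}, $v$ is bounded in $\Ld^{p_0}(\Omega)$, and H\"older's inequality shows that $Y$ contributes $O(\lambda^{-\sigma})$. As $\E[v]=0$, we obtain
\[\E[v\cdot(\Ss+\E[\Xi_\ell])v]\lesssim\lambda^{-\sigma}.\]
Step~1 gives $\|v\|\lesssim\lambda^{-\sigma}$, and then $\Xi e=\Xi_\ell e+O(\lambda^{-\sigma})$ by~\eqref{eq:pig}. Applying $S_{\lambda\ell/4}P^\bot$, we find $\|S_L\Xi e\|\lesssim\lambda^{-\sigma}$ for all $L\ge\lambda^{2\lambda^2+1}$. The statement on $m_2$ follows from~\eqref{eq:omega} and~\eqref{eq:weak} with $\ell=\sqrt L$.
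\end{proof}

\subsection{Central limit scaling}

\begin{prop}\label{prop:clt}
For $p\in\{2,4,6\}$ and $L\ge1$,
\begin{equation}\label{eq:clt}
\|\tau_L(x,y)\|_{\Ld^p(\Omega)}\prec L^{-\min\{d/2,\,\gamma/p\}}\langle x-y\rangle^{-N}.
\end{equation}
Moreover, for deterministic $f,g$ with spectrum in $B_{100/L}$,
\begin{equation}\label{eq:mean}
\|\langle f,T_Lg\rangle\|_{\Ld^2(\Omega)}\lesssim L^{-(\gamma\wedge2)/6}\|f\|_{\Ld^2}\|g\|_{\Ld^2}.
\end{equation}
\end{prop}

\begin{proof}
We split the proof into three steps.

\step1 Proof that for $\ell\ge1$ and $\lambda\ge2$, with $m_k=m_k(\ell)$,
\begin{equation}\label{eq:rec}
m_p(\lambda\ell)\lesssim\lambda^\eta\Big((\lambda^{-d}m_2)^{p/2}+\lambda^{-d(p-1)}m_p+\delta^pm_2^p+\ell^{-\gamma}\Big)+\lambda^{-N}.
\end{equation}
Work on scale $\ell$, and apply~\eqref{eq:cent} with $\Delta=K(S_1-S_\lambda)$. Set $f:=W^*\rho^\lambda_x$ and $g:=W'\rho^\lambda_y$. By~\eqref{eq:W}, these deterministic functions have $\Ld^2$ norm $O(1)$ and spectrum in $B_{100/\lambda}$. Hence their $\Ld^\infty$ norm is $O(\lambda^{-d/2})$. Since $f=\Pi f$, $g=\Pi g$, and $\Rc=\Pi\Rc\Pi$,
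\[\tau_{\lambda\ell}(x,y)=\langle f,\tau g\rangle-\delta P^\bot\langle\tau^*f,\Rc\tau g\rangle,\]
where $\tau$ is the integral operator with kernel $\tau_\ell$. The last scalar product is at most $C(\|\tau^*f\|^2+\|\tau g\|^2)$.

Put $X_h(z):=\tau_\ell(z,z+h)$. By~\eqref{eq:tau} and the Cauchy--Schwarz inequality,
\begin{align*}
|\langle f,\tau g\rangle|&\lesssim\int_{|h|\le\lambda^\eta}\Big|\int f(z)\cdot X_h(z)g(z+h)\,dz\Big|\,dh+\lambda^{-N},\\
\|\tau g\|^2&\lesssim\lambda^{d\eta}\int_{|h|\le\lambda^\eta}\int|X_h(z)|^2|g(z+h)|^2\,dz\,dh+\lambda^{-N},
\end{align*}
and $\|\tau^*f\|^2$ is treated in the same way. In the first line, apply Lemma~\ref{lem:ros} to $X_h$. In the second line, the mean of $|X_h|^2$ is at most $m_2$, and we apply the lemma to $P^\bot|X_h|^2$. The $k$th moments of this variable are $O(m_k)$ because $X_h$ is bounded. This proves~\eqref{eq:rec}.

\step2 Proof that $m_2(L)\lesssim L^{-s}$ for some $s>0$.

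We have $m_2\lesssim1$, and $\delta^2m_2(\ell)\to0$ by Lemma~\ref{lem:qual}. In~\eqref{eq:rec}, choose first $\lambda$ large and then $\ell$ large. For any $\epsilon_0>0$, this gives a scale $\ell_0=\ell_0(\epsilon_0,d,C_0,\gamma)$ with $m_2(\ell_0)\le\epsilon_0$ and $\ell_0^{-\gamma}\le\epsilon_0^2$.

Let $A:=1\vee\frac2\gamma$. If $\epsilon$ is small enough, \eqref{eq:rec} shows that
\[m_2(\ell)\le\epsilon,\quad\ell^{-\gamma}\le\epsilon^2,\quad\epsilon^{-A}\le\lambda\le\epsilon^{-3A}\quad\Longrightarrow\quad m_2(\lambda\ell)\le\epsilon^{3/2},\quad(\lambda\ell)^{-\gamma}\le\epsilon^3.\]
Define $\epsilon_{j+1}=\epsilon_j^{3/2}$ and $\ell_{j+1}=\ell_j\epsilon_j^{-A}$. By induction, $m_2(L)\le\epsilon_{j+1}$ for $\ell_{j+1}\le L\le\ell_{j+2}$. Since $\ell_{j+2}\le\ell_0\epsilon_{j+1}^{-3A}$, we may take $s=1/(3A)$.

\step3 Conclusion.

Let $s_p\ge0$ be the supremum of the exponents $s$ for which $m_p(L)\lesssim_sL^{-s}$. Taking $\lambda=\ell^\theta$ in~\eqref{eq:rec}, we get for every $\theta>0$,
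\[(1+\theta)s_p\ge\min\big\{\tfrac p2(s_2+d\theta),\ s_p+d(p-1)\theta,\ ps_2,\ \gamma\big\}.\]
By Step~2, $s_2>0$. If $s_2<d\wedge\gamma$, this inequality fails for $p=2$ and small $\theta$. So $s_2\ge d\wedge\gamma$. For $p=4,6$, it then fails for small $\theta$ unless $s_p\ge\frac{pd}2\wedge\gamma$.

Interpolating with~\eqref{eq:tau} proves~\eqref{eq:clt}. Finally, \eqref{eq:omega} and~\eqref{eq:tau} give $\omega(\ell)\lesssim\ell^{\eta-(d\wedge\gamma)/2}$. Then~\eqref{eq:mean} follows from~\eqref{eq:weak} with $\ell=\sqrt L$.
\end{proof}

\subsection{The limiting covariance}
In this subsection $\gamma>2d$. Let
\[\Cc_L(x,y;x',y'):=\delta^2\Cov[\tau_L(x,y);\tau_L(x',y')],\qquad h:=\langle x-x'\rangle.\]
By~\eqref{eq:clt} and Lemma~\ref{lem:dec}(i),
\begin{equation}\label{eq:cov}
|\Cc_L|\lesssim\delta^2\langle x-y\rangle^{-N}\langle x'-y'\rangle^{-N}\min\big\{L^{\eta-d},\ h^{-N}+(Lh)^{-\gamma}\big\}.
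\end{equation}
The minimum is $\prec L^{-d}h^{-\gamma}$, and $\gamma>d+1$. We can therefore define
\[\Qc_L:=L^d\iiint\Cc_L(0,y;x',y')\,dy\,dx'\,dy',\qquad|\Qc_L|\prec\delta^2.\]
By stationarity, it does not matter which of the four variables is frozen.

\begin{lem}\label{lem:Q}
There are $\beta>0$ and a tensor $\Qc$ such that $|\Qc_L-\Qc|\lesssim\delta^2L^{-\beta}$ and~\eqref{eq:Q} holds.
\end{lem}

\begin{proof}
Let $R\ge L$, so that $\Pi_L\zeta_R=\zeta_R$. The autocorrelation of $\zeta_{R/L}$ at a point $x$ is $1+O(|x|L/R)$. By~\eqref{eq:tau} and~\eqref{eq:cov},
\begin{equation}\label{eq:QL}
\Big|\Cov\Big[\int\zeta_R\,\Xi_L;\int\zeta_R\,\Xi_L\Big]-\Qc_L\Big|\prec\delta^2\tfrac LR.
\end{equation}
Next we compare $\Xi_L$ with $\Xi$. Apply $KS_L$ to the second identity in~\eqref{eq:Xi}. Using~\eqref{eq:meyers}, \eqref{eq:tau}, and~\eqref{eq:clt}, we find
\[\|S_L\nabla\varphi\|_{\Ld^{p_0}(\Omega)}\lesssim\|\Pi_LP^\bot\Xi_L\|_{\Ld^4(\Omega)}\prec\delta L^{-d/2}.\]
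Let $\frac1q=\frac12-\frac1{p_0}$. Interpolating~\eqref{eq:mean} with the deterministic decay gives, for some $\sigma>0$,
\[\|\langle\rho^L_x,T_L\rho^L_y\rangle\|_{\Ld^q(\Omega)}\lesssim L^{-\sigma}\langle x-y\rangle^{-N}.\]
The first identity in~\eqref{eq:Xi} reads
\[\int\zeta_R(\Xi-\Xi_L)=L^{d/2}\iint\zeta_{R/L}(x)\,\langle\rho^L_x,T_L\rho^L_y\rangle\,(S_L\nabla\varphi)(Ly)\,dx\,dy.\]
By H\"older's inequality, its $\Ld^2(\Omega)$ norm is $\prec\delta(R/L)^{d/2}L^{-\sigma}$.

Combine this with~\eqref{eq:QL} and fix $\theta>0$ small. For $L^{1+\theta}\le R\le L^{1+3\theta}$, we obtain
\[\Big|\Cov\Big[\int\zeta_R\,\Xi;\int\zeta_R\,\Xi\Big]-\Qc_L\Big|\lesssim\delta^2L^{-\theta/2}.\]
If $L\le L'\le L^{1+\theta}$, the value $R=L^{1+3\theta}$ is allowed for both $L$ and $L'$. Hence $|\Qc_L-\Qc_{L'}|\lesssim\delta^2L^{-\theta/2}$. Summing along the scales $L^{(1+\theta)^j}$ proves both claims.
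\end{proof}

\section{Kernel estimates}\label{sec:kernel}

Our assumptions get weaker as $\gamma$ decreases, so we may assume $\gamma\le2d+\frac13$. Set
\[\nu:=\min\{\gamma,\ d+\tfrac\gamma2\}.\]
Thus $\nu=\gamma$ if $\gamma\le2d$, and $2d<\nu\le2d+\frac16$ otherwise.

We fix $\theta>0$, on which constants may now depend, and set $r:=L^\theta$. We work on scale $L$ and identify a convolution operator with its symbol. Let
\[\Sigma(\xi):=\Ac(i\xi/L)-\bar\Aa,\qquad K_0:=KS_1,\qquad K_1:=K-K_0,\qquad D:=K_0(1+\bar TK_0)^{-1}.\]
By~\eqref{eq:W} and~\eqref{eq:loc}, the symbol $D$ is supported in $B_2$ and satisfies $|\nabla^jD(\xi)|\lesssim_j|\xi|^{-j}$. A dyadic decomposition then bounds its kernel:
\begin{equation}\label{eq:D}
|D(x)|\lesssim\langle x\rangle^{-d}.
\end{equation}
A convolution of at most five such kernels and of some rapidly decaying ones is $O(\Phi)$, where
\[\Phi(x):=\langle x\rangle^{-d}\log^4(2+|x|),\qquad\Phi\in\Ld^2(\R^d).\]
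If $\gamma\le2d$, set $\Lambda^\times:=0$. If $\gamma>2d$, let $\Lambda^\times$ be the convolution operator with kernel
\begin{multline}\label{eq:cross}
\Lambda^\times(z-z'):=\int\Cc_L(z,y_1;x_3,y_3)\,\Cc_L(x_2,y_2;x_4,z')\\
\times D(y_1-x_2)D(y_2-x_3)D(y_3-x_4),
\end{multline}
integrated over $y_1,x_2,y_2,x_3,y_3,x_4$. Indices are contracted as in the matrix product $\tau D\tau D\tau D\tau$, with the first $\tau$ paired to the third and the second to the fourth.

\subsection{Decomposition of the symbol}

\begin{prop}\label{prop:dec}
We have $\Sigma=\Sigma^{\rm loc}-\Lambda^\times+\Sigma^{\rm err}$, where
\[\sup_\xi|\nabla^j\Sigma^{\rm loc}(\xi)|\lesssim_j\delta^2r^{2j+1}\quad(j\ge0),\qquad\int_{\R^d}|\Sigma^{\rm err}(\xi)|\,d\xi\prec\delta^2L^{-\nu}.\]
\end{prop}

\begin{proof}
Call a symbol \emph{negligible} if its $\Ld^1(d\xi)$ norm is $\prec\delta^2L^{-\nu}$. We split the proof into six steps.

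\step1 Finite expansion.

Let $\Sigma':=PT[K_1+K_0P^\bot]P$. Since $K_1+K_0P^\bot=KP^\bot+K_1P$, identities~\eqref{eq:res} and~\eqref{eq:rep} give
\begin{equation}\label{eq:SS}
\Sigma=(1-\Sigma'K_1)^{-1}\Sigma',\qquad(1-\Sigma'K_1)^{-1}=1+\Sigma K_1.
\end{equation}
Apply Lemma~\ref{lem:T} with $M=K_1$ and $\Delta=K_0P^\bot$. Here $W=P+P^\bot(1+\bar TK_0)^{-1}$, so $PW=W'P=P$ and $\Dc=DP^\bot$. Thus~\eqref{eq:cent} becomes
\begin{equation}\label{eq:Sp}
\Sigma'=\bar T-P\tilde T\Rc\tilde TP,\qquad\|\Rc\|\lesssim1,\qquad\Rc=\Pi\Rc\Pi.
\end{equation}
Iterate~\eqref{eq:R} twice on the left and three times on the right. With $\Lambda_n:=P\tilde T(\Dc\tilde T)^{n-1}P$, this gives
\begin{equation}\label{eq:exp}
\Sigma'=\bar T+\sum_{n=2}^6(-1)^{n-1}\Lambda_n+P\tilde T(\Dc\tilde T)^2\Rc(\tilde T\Dc)^3\tilde TP.
\end{equation}
Let $V(z;y)$ and $U(x;z)$ be the kernels of $\tilde T\Pi$ and $\Pi\tilde T$. By Lemma~\ref{lem:loc}, almost surely,
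\begin{equation}\label{eq:UV}
\|V(\cdot;y)\|_{\Ld^2(Q(z))}\lesssim\delta\langle y-z\rangle^{-N},\qquad\|U(x;\cdot)\|_{\Ld^2(Q(z))}\lesssim\delta\langle x-z\rangle^{-N}.
\end{equation}

\step2 The last term of~\eqref{eq:exp} is negligible.

This term equals $A_2^*\Rc A_3$, where
\[A_3:=\Pi(\tilde T\Dc)^3\tilde TP,\qquad A_2:=\Pi(\tilde T^*\Dc^*)^2\tilde T^*P.\]
These are stationary operators from $\Ld^2(\R^d)^d$ to $\Ld^2(\R^d\times\Omega)^d$. The kernel $A_3(0,z)$ is an integral of a chain made of three factors $\delta\tau DP^\bot$ and a final factor $U(\cdot;z)$. We use H\"older's inequality with each $\tau$ in $\Ld^6(\Omega)$ and with $U$ in $\Ld^\infty(\Omega;\Ld^2(Q(z)))$. For $A_2$ we take each $\tau$ in $\Ld^4(\Omega)$ instead. By~\eqref{eq:clt}, \eqref{eq:D}, and~\eqref{eq:UV},
\[\|A_k(0,\cdot)\|_{\Ld^2(\Omega\times Q(z))}\prec\delta L^{-\min\{kd/2,\,\gamma/2\}}\Phi(z),\qquad k=2,3.\]
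By stationarity and Plancherel's identity, $A_k^*A_k$ is a nonnegative multiplier $\beta_k(\xi)$ with
\[\int\tr\beta_k(\xi)\,d\xi=(2\pi)^d\,\E\int|A_k(0,z)|^2\,dz\prec\delta^2L^{-\min\{kd,\,\gamma\}}.\]
Test the inequality $|\langle\phi,A_2^*\Rc A_3\psi\rangle|\lesssim\|A_2\phi\|\|A_3\psi\|$ on functions whose spectrum shrinks to a point. This bounds the symbol of $A_2^*\Rc A_3$ almost everywhere by $C|\beta_2|^{1/2}|\beta_3|^{1/2}$. Its $\Ld^1$ norm is thus $\prec\delta^2L^{-\min\{d,\gamma/2\}-\gamma/2}=\delta^2L^{-\nu}$.

\step3 Cumulant expansion of $\Lambda_n$.

Put $X_1=V(z;y_1)$, $X_n=U(x_n;z')$, and $X_i=\delta\tau(x_i,y_i)$ for $1<i<n$. The kernel of $\Lambda_n$ is
\[\Lambda_n(z,z')=\int\E\big[X_1D(y_1-x_2)P^\bot X_2\cdots D(y_{n-1}-x_n)P^\bot X_n\big].\]
The integral converges absolutely after testing with Schwartz functions in $z$ and $z'$.

Expand each $P^\bot$ as $1-P$, and write moments in terms of cumulants. A partition $\pi$ of $\{1,\dots,n\}$ then appears with the coefficient $\sum_J(-1)^{|J|}$. Here $J$ runs over the subsets of the set of those $j<n$ for which $\{1,\dots,j\}$ is a union of blocks. Hence only \emph{irreducible} partitions, for which there is no such $j$, survive. Partitions with a singleton vanish because the $X_i$ are centered. So $\Lambda_n=\sum_\pi\Lambda_\pi$, where in $\Lambda_\pi$ the expectation is replaced by the product of the cumulants of the blocks. Each $\Lambda_\pi$ is translation invariant.

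\step4 Partitions in which $1$ and $n$ share a block.

Translate all variables by $-y_1$, and use Plancherel's identity for the integral over $y_1$. The symbol $\Lambda_\pi(\xi)$ is then given by the same integral with $y_1=0$ frozen, and with $X_1,X_n$ replaced by the Fourier transforms $\hat V(\xi;0)$ and $\hat U(x_n;-\xi)$. The factors $D$ and the decay in $x_i-y_i$, integrated over all variables but $x_n$, produce a weight $O(\Phi(x_n))$. Split $\Lambda_\pi=\Lambda_\pi^{\rm near}+\Lambda_\pi^{\rm far}$ according to whether $|x_n|\le r$ or $|x_n|>r$.

By~\eqref{eq:UV}, $|\nabla_\xi^j\hat V|\lesssim_j\delta$ and $|\nabla_\xi^j\hat U|\lesssim_j\delta\langle x_n\rangle^j$. Hence
\begin{equation}\label{eq:near}
|\nabla^j\Lambda_\pi^{\rm near}(\xi)|\lesssim_j\delta^2r^{j+1}.
\end{equation}
For the far part, $\delta^{-1}\hat V$ and $\delta^{-1}\hat U$ are $\Ld^2(d\xi)$-valued variables, localized at $0$ and at $x_n$. Apply Lemma~\ref{lem:dec}(ii) to their block, with the normalized variables $\langle x_i-y_i\rangle^N\tau(x_i,y_i)$ for the other indices. We obtain
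\[\int|\Lambda_\pi^{\rm far}(\xi)|\,d\xi\lesssim\delta^2\int_{|x|>r}\Phi(x)\big(|x|^{-N}+(L|x|)^{-\gamma}\big)\,dx\lesssim\delta^2L^{-\gamma}.\]
So $\Lambda_\pi^{\rm far}$ is negligible.

\step5 Partitions in which $1$ and $n$ lie in different blocks.

We first show that the symbol of $\Lambda_\pi$ is supported in $\bar B_{28}$. In $\langle\phi,\Lambda_\pi\psi\rangle$, the block of $1$ has at most four elements. Its cumulant involves $\phi$ and at most seven translates of $\rho$, but not $\psi$. Since $D=S_{1/2}DS_{1/2}$, we may replace $\rho$ by $S_{1/2}\rho$, which has spectrum in $\bar B_4$.

By stationarity, translating $\phi$ by $h$ has the same effect on this cumulant as translating the other functions by $-h$. As a function of $h$, the cumulant therefore has spectrum in $\bar B_{28}$. It thus vanishes if $\hat\phi$ is supported away from that ball, which proves the claim.

It follows that $\Lambda_\pi=\Pi\Lambda_\pi\Pi$. This means that $X_1$ and $X_n$ may be replaced by $\delta\tau(z,y_1)$ and $\delta\tau(x_n,z')$. A cumulant of order $k$ is bounded by a constant times the product of the $\Ld^k(\Omega)$ norms of its entries. We use~\eqref{eq:clt} and~\eqref{eq:tau} in two cases.
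\begin{enumerate}[---]
\item If $\gamma\le2d$, each block gives at least a factor $L^{-d\wedge\gamma}$, and there are at least two blocks. So the kernel of $\Lambda_\pi$ is $\prec\delta^4L^{-\gamma}\Phi$.
\item If $\gamma>2d$, each $\tau$ gives a factor $L^{-d/2}$, as blocks have size at most four. So the kernel of $\Lambda_\pi$ is $\prec\delta^4L^{-nd/2}\Phi$.
\end{enumerate}
Since the symbol has bounded support, its $\Ld^1$ norm is controlled by the $\Ld^2$ norm of the kernel. Hence $\Lambda_\pi$ is negligible, unless $\gamma>2d$ and $n=4$. In that case irreducibility forces $\pi=\{\{1,3\},\{2,4\}\}$, so $\Lambda_\pi=\Lambda^\times$, and
\begin{equation}\label{eq:crossL2}
\|\Lambda^\times\|_{\Ld^2(d\xi)}\prec\delta^4L^{-2d}.
\end{equation}

\step6 Conclusion.

We have shown that $\Sigma'=Z-\Lambda^\times+E$, where $E$ is negligible and $Z:=\bar T+\sum_\pi\pm\Lambda_\pi^{\rm near}$. By~\eqref{eq:loc} and~\eqref{eq:near}, $|\nabla^jZ|\lesssim_j\delta^2r^{j+1}$.

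It remains to pass from $\Sigma'$ to $\Sigma$. Choose a smooth compactly supported function $F$ of two matrices that equals $(1-XY)^{-1}X$ near the compact set
\[\big\{(X,Y):\ |X|,\ |Y|,\ |(1-XY)^{-1}|\le C\big\}.\]
For $C$ large enough, \eqref{eq:SS} gives $\Sigma=F(\Sigma',K_1)$. Define $\Sigma^{\rm loc}:=F(Z,K_1)$. All derivatives of $K_1$ are bounded, and $F(0,\cdot)$ vanishes near the values of $K_1$. The chain rule therefore gives the claimed bounds on $\Sigma^{\rm loc}$. As $F$ is Lipschitz and $\partial_XF(0,K_1)$ is the identity,
\[|\Sigma-\Sigma^{\rm loc}+\Lambda^\times|\lesssim|E|+(|\Sigma'|+|\Lambda^\times|)|\Lambda^\times|.\]
For deterministic $\phi,\psi$ with spectrum in $B_{50}$, formula~\eqref{eq:Sp} and the bound~\eqref{eq:clt} give
\[|\langle\phi,(\Sigma'-\bar T)\psi\rangle|\lesssim\|\tau^*\phi\|_{\Ld^2(\R^d\times\Omega)}\|\tau\psi\|_{\Ld^2(\R^d\times\Omega)}\prec L^{-d\wedge\gamma}\|\phi\|\|\psi\|.\]
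Together with~\eqref{eq:mean}, this shows that
\begin{equation}\label{eq:small}
|\bar T(\xi)|+|\Sigma'(\xi)|\lesssim L^{-(\gamma\wedge2)/6}\qquad\text{on }B_{50}.
\end{equation}
When $\gamma>2d$ the right-hand side is $L^{-1/3}$. By~\eqref{eq:crossL2}, the term $(|\Sigma'|+|\Lambda^\times|)|\Lambda^\times|$ is then negligible.
\end{proof}

\subsection{Proof of Theorems~\ref{th:decay} and~\ref{th:asymp}}
Let $R:=|x-y|$ be large, and define $L$ by $R=L^{1+3\theta}$.

\step1 Local part and error.

In the original variables, $\Sigma^{\rm loc}$ is $\delta^2r$ times an $L^{1+2\theta}$-local multiplier. By Lemma~\ref{lem:loc}(i), it contributes $O(\delta^2R^{-N})$ to $\cro{\Ac(\nabla)}(x,y)$. The kernel of $\Sigma^{\rm err}$ in the original variables is bounded pointwise by
\[L^{-d}\|\Sigma^{\rm err}\|_{\Ld^1(d\xi)}\prec\delta^2L^{-d-\nu}.\]
If $\gamma\le2d$, this proves~\eqref{eq:main2}, since $\theta$ is arbitrary. If $\gamma>2d$, fix $\theta$ so small that $3d(1+3\theta)<d+\nu$. Both contributions are then $O(\delta^2R^{-3d-\beta})$ for some $\beta>0$.

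\step2 The crossing term.

Let $\gamma>2d$, and return to scale $L$. Interpolating~\eqref{eq:small} with~\eqref{eq:loc} gives $|\nabla^j\bar T|\lesssim_jL^{-1/4}$ on $B_2$. So $D-K_0=-K_0\bar TD$ satisfies~\eqref{eq:D} with an extra factor $L^{-1/4}$. Moreover, the kernel of $K_0-K=-K_1$ decays rapidly at infinity. Hence
\begin{equation}\label{eq:DH}
D(w)=-H(w)+O\big(L^{-1/4}|w|^{-d}+|w|^{-N}\big),\qquad|w|\ge1.
\end{equation}
We evaluate~\eqref{eq:cross} at $w=z-z'$ with $|w|\simeq R/L=r^3$. Consider first the region where one of $y_1,x_3,y_3$ is at distance more than $r$ from $z$, or one of $x_2,y_2,x_4$ is at distance more than $r$ from $z'$. By~\eqref{eq:cov} and~\eqref{eq:D}, it contributes $O(\delta^4L^{-\gamma})$.

In the remaining region, \eqref{eq:DH} and the evenness of $H$ show that each of the three factors $D$ equals
\[-H(w)+O\big(|w|^{-d}(L^{-1/4}+r^{-2})\big).\]
By~\eqref{eq:cov}, each covariance integrates over this region to $L^{-d}\Qc_L+O(\delta^2L^{-\gamma})$, and its absolute integral is $\prec\delta^2L^{-d}$. Lemma~\ref{lem:Q} allows us to replace $\Qc_L$ by $\Qc$. Comparing with~\eqref{eq:Kinf}, we get for some $\sigma>0$,
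\[-\Lambda^\times(w)=L^{-2d}\big(\Kc(w)+O(\delta^4L^{-\sigma}|w|^{-3d})\big)+O(\delta^4L^{-\gamma}).\]
In the original variables the kernel is $-L^{-d}\Lambda^\times(\cdot/L)$. By homogeneity, it equals $\Kc+O(\delta^4R^{-3d-\beta})$ on $Q(x)-Q(y)$. Together with Step~1 and Lemma~\ref{lem:Q}, this proves Theorem~\ref{th:asymp}, and hence~\eqref{eq:main1}.

\step3 Regularity of the symbol.

The symbol of a convolution operator $A$ with summable local norms is
\[\sum_{z\in\Z^d}\big\langle e^{i\xi\cdot x}\one_{Q(z)},A(e^{i\xi\cdot x}\one_{Q(0)})\big\rangle.\]
Differentiating term by term as in~\cite[Section~5.5]{DLP}, the bound $\cro A(x,y)\lesssim\langle x-y\rangle^{-d-s}$ implies that the symbol lies in $C^{s'}_b$ for all $s'<s$. This completes the proof of Theorem~\ref{th:decay}.\qed

\section{Ensemble averages, optimality, and the lattice}\label{sec:appl}

\subsection{Proof of Corollary~\ref{cor:hom}}
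On scale $L$, we have $\Sigma=\Sigma'$ on $B_1$ by~\eqref{eq:SS}. Letting $L\to\infty$ in~\eqref{eq:small} shows that $\Ac(0)=\bar\Aa$. By Theorem~\ref{th:decay},
\[\Ac(i\xi)=\sum_{k<s}\Ac_k(i\xi)+O(|\xi|^s),\qquad s<\gamma\wedge2d.\]
If $\gamma>2d$, Theorem~\ref{th:asymp} and Step~3 above show that $\Ac(i\xi)$ is the sum of a $C^{2d}_b$ function and of $\int_{|x|>1}e^{-ix\cdot\xi}\Kc(x)\,dx$. Subtract from the exponential its Taylor polynomial of degree $2d-1$. For $|\xi|\le1$, the region $|x|>1/|\xi|$ then contributes $O(|\xi|^{2d})$. On $1<|x|<1/|\xi|$, the term of degree $2d$ produces a logarithm, and the remainder is again $O(|\xi|^{2d})$. Therefore
\[\Ac(i\xi)=\sum_{k<2d}\Ac_k(i\xi)+\log\tfrac1{|\xi|}\,\Pc(i\xi)+O(|\xi|^{2d}).\]
By~\eqref{eq:av}, the Fourier transform of $\E[\nabla u_{\e,f}]$ is
\[-\frac{\xi\,(\xi\cdot\hat f(\xi))}{\xi\cdot\Ac(i\e\xi)\xi}.\]
For $|\xi|\le\e^{-1/2}$, insert the above expansions and expand the denominator in a geometric series. The terms of order $\e^n$ and $\e^{2d}|\log\e|$ are the Fourier transforms of $\nabla\tilde u^n$ and $\nabla\tilde w$. Frequencies $|\xi|>\e^{-1/2}$ contribute $O_f(\e^N)$, because the multiplier is bounded and $\hat f$ decays rapidly.\qed

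\subsection{Proof of Proposition~\ref{prop:opt}}
(i) For $|t|\le\frac12$ the assumptions hold with a common $C_0$, and $\delta\le|t|$. Moreover $\Xi=tg\Id+O(t^2)$ in $\Ld^2(\Omega)$. Divide~\eqref{eq:Q} by $t^2$, and let first $t\to0$ and then $R\to\infty$. This gives
\[t^{-2}\Qc\to q\,\Id\otimes\Id,\qquad q:=\int\E[g(0)g(x)]\,dx>0.\]
Since $\bar\Aa\to\Id$, we have $t^{-4}\Kc(z)\to q^2|\mathbb S^{d-1}|^{-3}(d\,z\otimes z-\Id)^3$ uniformly for $|z|=1$. Here
\[(d\,z\otimes z-\Id)^3=d(d^2-3d+3)\,z\otimes z-\Id.\]
For $|\xi|=1$, the ratio of the spherical integrals of $(z\cdot\xi)^{2d+2}$ and $(z\cdot\xi)^{2d}$ is $\frac{2d+1}{3d}$. So the limit of $(-1)^dt^{-4}\,\xi\cdot\Pc(i\xi)\xi$ is a positive multiple of
\[\tfrac13(d^2-3d+3)(2d+1)-1\ \ge\ \tfrac23.\]
For small $t\ne0$, the function $\xi\cdot\Pc(i\xi)\xi$ thus vanishes only at $\xi=0$, which proves~(i).

\smallskip
(ii) Here $T_L$ is self-adjoint, so $\tau_L(x,y)^T=\tau_L(y,x)$. Hence $\Qc$ is the covariance of a symmetric matrix. Taking $\zeta$ radial in~\eqref{eq:Q} shows that $\Qc$ is isotropic. Thus
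\[\Qc_{ijkl}=q_1\delta_{ij}\delta_{kl}+q_2(\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk})\]
for some $q_1,q_2\in\R$. Averaging~\eqref{eq:Kinf} first over $\Gamma$ and then over $\Gamma'$ gives
\[\Kc=\big((q_1+q_2)^2+2q_2^2\big)H^3+q_2(2q_1+q_2)\tr(H^2)\,H.\]
The matrix $\bar\Aa$ is scalar, so the eigenvalues of $H(x)$ are proportional to $d-1$ and $-1$. For $d\ge3$, the matrices $H^3$ and $H$ are therefore linearly independent. Hence $\Kc\equiv0$ forces $q_1=q_2=0$.

\smallskip
(iii) Place balls at the points of a unit-intensity Poisson process, with i.i.d.\ radii satisfying $\Pm[\varrho>s]=s^{-d-\gamma}$ for $s\ge1$. Let $g$ be the centered indicator function of their union.

Take $U,V$ as in (M$_\gamma$). A ball of radius larger than $r/3$ meets $U\cup V$ with probability $O(r^{-\gamma})$. The smaller balls that meet $U$ are independent of those that meet $V$. So the fields $\Aa=(1+tg)\Id$, $|t|\le\frac12$, satisfy (M$_\gamma$) uniformly. With $\mu(x):=\E|B_\varrho\cap(x+B_\varrho)|$,
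\[\E[g(0)g(x)]=e^{-2\mu(0)}(e^{\mu(x)}-1)\simeq\langle x\rangle^{-\gamma}.\]
By~\eqref{eq:rep}, the operators $t^{-2}(\Ac(\nabla)-\E[\Aa])$ converge in norm as $t\to0$. The limit has the off-diagonal kernel $\E[g(0)g(x)]H(x)$, with $H$ computed for $\bar\Aa=\Id$. Its local norms are of exact order $|x|^{-d-\gamma}$. This rules out a uniform bound~\eqref{eq:main2} with $\eta<0$.\qed

\subsection{Proof of Proposition~\ref{prop:lattice}}
Let $e(\xi):=(e^{i\xi_j}-1)_{1\le j\le d}$, and take for $K$ the multiplier on the torus with symbol
\[\frac{e(\xi)e(\xi)^*}{e(\xi)^*\bar\Aa\,e(\xi)}.\]
Since $\bar\Aa$ is symmetric, $K$ is self-adjoint, $0\le K\le\bar\Aa^{-1}$, and $K\bar\Aa K=K$. The symbol is smooth away from $0$, with $j$th derivatives $O(|\xi|^{-j})$.

Restrict all scales to $\ell,L\ge100$, so that every frequency cut-off fits in the torus. Working on scale $L$ now means working on $L^{-1}\Z^d$, with integrals taken against $L^{-d}$ times counting measure. By Poisson summation, the restriction of $\rho$ to this lattice is still the kernel of $\Pi$.

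With these conventions, Sections~\ref{sec:det}--\ref{sec:kernel} use only the listed properties of $K$, with one exception: the identification of $H$ in~\eqref{eq:DH}. For this, note that on $B_2$ the difference between $K(\xi/L)$ and the continuum symbol has $j$th derivatives $O(L^{-1}|\xi|^{-j})$. It contributes $O(L^{-1}|w|^{-d})$ to $D(w)$, so~\eqref{eq:DH} remains valid.\qed

\end{document}
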